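\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbF}{{\mathbb{F}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calF}{{\mathcal{F}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calS}{{\mathcal{S}}}
\newcommand{\frakm}{{\mathfrak{m}}}
\newcommand{\bfT}{{\mathbf{T}}}
\newcommand{\bfU}{{\mathbf{U}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rSh}{{\mathrm{Sh}}}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\begin{document}

\title[Kohnen's plus space]{A $2$-adic approach to Kohnen's plus space
and the non-vanishing of central $L$-values}
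\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the correspondence between Kohnen's plus space of weight
$k+\frac12$ and cusp forms of weight $2k$ and level one is given by a
single Shimura lift, the same for all $k$ of a given parity. In
particular, every cuspidal eigenform of level one and weight divisible
by $4$ has a non-zero central $L$-value. More generally, this holds for
every newform on $\Gamma_0(2^r)$ with root number $+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a positive integer. Let $S_{2k}(N)$ be the space of cusp
forms of weight $2k$ on $\Gamma_0(N)$, and $S_{k+1/2}(4)$ the space of
cusp forms $g=\sum c(n)q^n$ of weight $k+\frac12$ on $\Gamma_0(4)$.
Kohnen's plus space $S^+_{k+1/2}(4)$ is cut out by the condition that
$c(n)=0$ unless $(-1)^kn\equiv 0,1 \pmod 4$. Let $D$ be a fundamental
discriminant with $(-1)^kD>0$, where $D=1$ is allowed, and let $\chi_D$
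be its character. The $D$-th Shimura lift
\begin{equation} \label{eq1}
\calS_D\, g=\sum_{n\geq 1}\Big(\sum_{d\mid n}\chi_D(d)\,d^{k-1}\,
c\big(|D|n^2/d^2\big)\Big)q^n
\end{equation}
maps $S^+_{k+1/2}(4)$ to $S_{2k}(1)$. Kohnen \cite{Ko} proved that these
two spaces are isomorphic Hecke modules, and that some linear
combination of the maps $\calS_D$, depending on $k$, is an isomorphism.
If an eigenform $g$ corresponds to the normalized eigenform $f$, then
$\calS_D\,g=c(|D|)f$. By Kohnen and Zagier \cite{KZ},
\begin{equation} \label{eq2}
\frac{|c(|D|)|^2}{\langle g,g\rangle}=\frac{(k-1)!}{\pi^k}\,|D|^{k-1/2}\,
\frac{L(f\otimes\chi_D,k)}{\langle f,f\rangle}.
\end{equation}

Loke and Savin \cite{LS} explained the plus space in terms of the
two-fold cover $G(\bbA)$ of $\SL_2(\bbA)$. Let $\calA_k$ be the set of
genuine irreducible cuspidal representations $\pi=\otimes\pi_v$ of
$G(\bbA)$ which are unramified at all odd primes and whose real
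component is the holomorphic discrete series of lowest weight
$k+\frac12$. Their main global theorem matches the eigenforms in the
plus space with those $\pi\in\calA_k$ for which $\pi_2$ contains the
pseudo-spherical type. They also treat the case where $\pi_2$ is a
Steinberg representation. The theory has since been extended to other
fields and groups; see \cite{HI}, \cite{TW} and \cite{KT}.

These results match eigenforms only up to scalars, because they do not
single out a Fourier coefficient which is always non-zero. For even $k$
the natural candidate is $c(1)$. By \eqref{eq2}, it works if and only if
$L(f,k)\neq 0$ for every eigenform $f$ in $S_{2k}(1)$. This is a well
known conjecture, which would follow from Maeda's conjecture \cite{CF}.
The best unconditional results known to us give non-vanishing for a
positive proportion of the eigenforms \cite{Lu}. Asymptotically, the
proportion is at least one fifth in each large weight \cite{BF}, and at
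least one half on average over the weights \cite{IS}.

In this paper we prove the conjecture, and we allow $\pi_2$ to be
arbitrary. Call a positive integer {\it basic} if its odd part is one of
the following: $1$; a prime congruent to $3$ or $5$ modulo $8$; a prime
congruent to $7$ modulo $16$; a product $pp'$ of primes with $p\equiv 3$
and $p'\equiv 5 \pmod 8$. Our main results hold for every $k$.
\begin{itemize}
\item If $|D|$ is basic then $\calS_D: S^+_{k+1/2}(4)\to S_{2k}(1)$ is an
isomorphism (Theorem \ref{Tplus}). For example, one can take $D=1$ for
even $k$ and $D=-3$ for odd $k$.
\item Shimura's original lift of index $2$ is an isomorphism from the
whole space $S_{k+1/2}(4)$ onto $S_{2k}(2)$ (Theorem \ref{Tfull}).
\item If $\pi\in\calA_k$ and $t$ is basic, then $\pi$ has a non-zero
$t$-th Fourier coefficient as soon as $\pi_2$ has the corresponding
Whittaker functional (Theorem \ref{Tglobal}).
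\item If $f$ is a newform in $S_{2k}(2^r)$, and $D$ is a fundamental
discriminant of either sign with $|D|$ basic, then
$L(f\otimes\chi_D,k)\neq 0$ if and only if the root number of
$f\otimes\chi_D$ is $+1$ (Theorem \ref{TL}).
\end{itemize}

The method is $2$-adic. Since the theta function is congruent to $1$
modulo $2$, a form of half integral weight is congruent to a form of
integral weight. Ono and Skinner \cite{OS} used this fact to produce many
non-vanishing twists of a fixed newform. Our starting point is that, under
this congruence, the Hecke operator $\bfT_{p^2}$ of half integral weight
becomes the {\it square} of the Hecke operator $T_p$. Nicolas and Serre
\cite{NS2} showed that the Hecke algebra of level one modulo $2$ is
$\bbF_2[[T_3,T_5]]$. This ring is free of rank four over its subring of
squares, with one generator for each square class in $\bbZ_2^\times$.
In Section \ref{S2} we deduce a multiplicity one statement modulo $2$
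for each square class. In Sections \ref{S3} and \ref{S4} we lift it to
characteristic zero. The outcome is that, within a $2$-adic square
class, the ratios of Fourier coefficients of an eigenform are given by
universal power series in two Hecke eigenvalues.

We apply this to automorphic representations in Section \ref{S5}. In
Section \ref{S6} we consider an arbitrary level. There we show that
every newform on $\Gamma_0(M)$ has a non-vanishing quadratic twist whose
discriminant is bounded in terms of the odd part of $M$ alone,
independently of the weight. We return to the plus space in Section
\ref{S7}.

One would like to know whether $\calS_D$ is an isomorphism for all $D$.
We do not settle this. We obtain further discriminants from a
congruence modulo $8$ (Theorem \ref{Tcong}), and the smallest one left
open is $D=17$. For every $D$ we prove that the kernel of $\calS_D$ has
dimension $O(\sqrt k\sum_{p\mid D}\sqrt p)$ (Theorem \ref{Tker}), whereas
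the plus space has dimension about $k/6$. In Theorem \ref{TL} some
restriction on $D$ is necessary. Indeed, the curve $y^2=x^3-34^2x$ is a
twist of a curve of conductor $32$; it has root number $+1$ and its
central value vanishes.

\section{Hecke algebra modulo $2$} \label{S2}

We write $a_n(h)$ for the $n$-th coefficient of a power series $h$, and
set $a_n(h)=0$ if $n$ is not an integer. For an odd prime $p$, the
operator $T_p$ on $\bbF_2[[q]]$ is defined by
$a_n(T_ph)=a_{pn}(h)+a_{n/p}(h)$. If we apply it twice, the term
$a_n(h)$ occurs twice when $p\mid n$ and once otherwise. Hence
\begin{equation} \label{eq3}
a_n(T_p^2h)=a_{p^2n}(h)+\Big(\frac np\Big)a_n(h)+a_{n/p^2}(h)
\qquad\text{in } \bbF_2.
\end{equation}

The discriminant function $\Delta$ reduces modulo $2$ to
$\sum_{m\geq 0}q^{(2m+1)^2}$, which we also denote by $\Delta$. Let
$\calF\subset\bbF_2[\Delta]$ be the span of the odd powers of $\Delta$.
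We need the following results of Nicolas and Serre. Parts (i) and (ii)
are in \cite{NS2}, and part (iii) is in \cite{NS1}.

\begin{thm}[Nicolas and Serre] \label{TNS}
The operators $T_p$ preserve $\calF$ and are locally nilpotent on it.
Thus the formal power series ring $A=\bbF_2[[T_3,T_5]]$ acts on $\calF$.
Let $\frakm$ be its maximal ideal.
\begin{enumerate}[(i)]
\item The pairing $(T,h)\mapsto a_1(Th)$ identifies $A$ with the linear
dual of $\calF$. Each $T_p$ is given by an element of $\frakm$.
\item The monomials $T_3$, $T_5$ and $T_3T_5$ occur in $T_p$ if and only
if $p\equiv 3\pmod 8$, $p\equiv 5\pmod 8$ and $p\equiv 7\pmod{16}$,
respectively.
\item There is an absolute constant $C$ such that, for odd $n$, the form
$\Delta^n$ is killed by $\frakm^j$ for some $j\leq C\sqrt n$.
\end{enumerate}
\end{thm}

For a positive integer $n$ put
\[
[n]=n\,\bbZ_2^{\times 2}=n(1+8\bbZ_2),
\]
and let $n_0$ be the smallest positive integer in $[n]$. Then
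$n_0=2^ea$ with $a\in\{1,3,5,7\}$, so $n_0$ is basic. If $i$ is odd, all
exponents occurring in $\Delta^i$ are congruent to $i$ modulo $8$.
Moreover $\Delta^{2^ei}(q)=\Delta^i(q^{2^e})$. So $\Delta^n$ is supported
on $[n]$ for every $n\geq 1$. It follows that
\[
\calF_t:=\{h\in\bbF_2[\Delta]: a_n(h)=0\text{ for all } n\notin[t]\}
\]
is spanned by the $\Delta^n$ with $n\in[t]$. We let $\bbF_2[[X,Y]]$ act
on $\calF_t$, and on its dual, by
\[
X=T_3^2,\qquad Y=T_5^2.
\]
The order of vanishing of a power series at the origin is denoted by
$\ord$.

\begin{prop} \label{Pmod2}
The dual of $\calF_t$ is a free $\bbF_2[[X,Y]]$-module of rank one,
generated by the functional $a_{t_0}$. For $n\in[t]$ write
$a_n=\bar P_n\cdot a_{t_0}$ with $\bar P_n\in\bbF_2[[X,Y]]$. If the odd
part $m$ of $n$ is square-free, then
\begin{enumerate}[(i)]
\item $\bar P_n$ is a unit if and only if $n$ is basic;
\item $\bar P_n\neq 0$, and $\ord\bar P_n\leq C\sum_{p\mid m}\sqrt p$.
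\end{enumerate}
\end{prop}

\begin{proof}
The substitution $q\mapsto q^{2}$ commutes with every $T_p$. We may
therefore assume that $t_0=a\in\{1,3,5,7\}$ and $n=m$. We have
$\calF=\calF_1\oplus\calF_3\oplus\calF_5\oplus\calF_7$. By Theorem
\ref{TNS}(i) there is a dual decomposition
$A=A_1\oplus A_3\oplus A_5\oplus A_7$. Since $T_p$ maps $\calF_b$ to
$\calF_{pb}$, the monomial $T_3^iT_5^j$ lies in $A_a$ where
$a\equiv 3^i5^j\pmod 8$. Consequently
\[
A_1=\bbF_2[[T_3^2,T_5^2]],\quad A_3=T_3A_1,\quad A_5=T_5A_1,\quad
A_7=T_3T_5A_1.
\]
For odd square-free $m$, the functional $a_m$ corresponds to
$T_m=\prod_{p\mid m}T_p$. In particular $T_7\in A_7$, and
$A_7=T_7A_1$ by Theorem \ref{TNS}(ii). So $A_a=T_aA_1$ in all four
cases. This proves the first assertion, and it gives
\begin{equation} \label{eq4}
\prod_{p\mid m}T_p=T_a\cdot\bar P_m(T_3^2,T_5^2).
\end{equation}

By \eqref{eq4}, $\bar P_m$ is a unit exactly when
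$\sum_{p\mid m}\ord T_p$ equals $\ord T_a$. The latter is $0,1,1,2$ for
$a=1,3,5,7$. Now $T_p$ lies in $\frakm$ and in the summand of $A$
indexed by $p$ modulo $8$. By Theorem \ref{TNS}(ii), $\ord T_p$ is $1$
if $p\equiv 3,5\pmod 8$, and $2$ if $p\equiv 7\pmod{16}$. It is at least
$4$ if $p\equiv 15\pmod{16}$, and at least $2$ if $p\equiv 1\pmod 8$.
Part (i) follows.

Finally $a_1(T_p\Delta^p)=a_p(\Delta^p)=1$. Thus $T_p$ does not kill
$\Delta^p$, and $\ord T_p\leq C\sqrt p$ by Theorem \ref{TNS}(iii). Since
$A$ is a domain, (ii) follows from \eqref{eq4}.
\end{proof}

\section{$2$-adic modular forms of half integral weight} \label{S3}

We fix an isomorphism $\bbC\cong\overline{\bbQ}_2$ and write $|\cdot|_2$
for the $2$-adic absolute value. Let $E$ be a finite extension of
$\bbQ_2$, with ring of integers $\calO$, uniformizer $\varpi$ and residue
field $\bbF$. Every continuous character $\bbZ_2^\times\to\calO^\times$
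is trivial modulo $\varpi$, because $\bbZ_2^\times$ is a pro-$2$ group.

Let $N$ be odd. Let $V(N)$ be Katz's ring of generalized $2$-adic modular
functions on $\Gamma_1(N)$ over $\calO$ which are holomorphic at the
cusps. It is the ring of functions on the Igusa tower. We use the
following standard properties; see \cite{K1} and Chapter V of \cite{K2}.
\begin{enumerate}[(a)]
\item The ring $V(N)$ is $\varpi$-adically complete. The $q$-expansion
embeds it in $\calO[[q]]$ with torsion-free cokernel.
\item The group $\bbZ_2^\times\times(\bbZ/N\bbZ)^\times$ acts on $V(N)$
by algebra automorphisms. We write $\langle u\rangle$ for the action of
$u\in\bbZ_2^\times$. A classical form of integral weight $w$, level
$2^rN$ and character $\chi_{(2)}\chi_{(N)}$, with coefficients in
$\calO$, lies in $V(N)$. The operator $\langle u\rangle$ acts on it by
$u^w\chi_{(2)}(u)$, and $(\bbZ/N\bbZ)^\times$ acts by $\chi_{(N)}$.
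\item The derivation $\partial=q\,d/dq$ preserves $V(N)$, and
$\langle u\rangle\partial=u^2\partial\langle u\rangle$.
\item The $\bbZ_2^\times$-invariants of $V(N)/\varpi$ are the regular
functions on the complement of the supersingular points in
$X_1(N)_{\bbF}$.
\end{enumerate}
Until Section \ref{S6} we only need $V=V(1)$. The only supersingular
$j$-invariant in characteristic $2$ is $0$, and $1/j\equiv\Delta\pmod 2$.
So in this case the ring in (d) is $\bbF[\Delta]$.

Let $\theta=\sum_{m\in\bbZ}q^{m^2}$. It is a unit in $\bbZ[[q]]$ and
$\theta\equiv 1\pmod 2$. Its square has weight $1$, level $4$ and
character $\chi_{-4}$. By (a) and (b), $\theta^2$ is a unit in $V$. Put
\[
W=\theta V\subset\calO[[q]],\qquad
\langle u\rangle(\theta h)=\theta\cdot\langle u\rangle h .
\]
Then $W$ is complete and $\calO[[q]]/W$ is torsion-free. An invariant
element of $W$ reduces to an element of $\bbF[\Delta]$.

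Let $M_{k+1/2}(2^r,\chi)$ be Shimura's space of modular forms of weight
$k+\frac12$ on $\Gamma_0(2^r)$ with even character $\chi$ \cite{Sh}. We
attach to it the character
\[
\kappa(u)=\chi(u)\big(\chi_{-4}(u)\,u\big)^k
\]
of $\bbZ_2^\times$. It satisfies $\kappa(-1)=1$. Let $g=\sum c(n)q^n$ be in
this space. In terms of $\kappa$, Shimura's formula for the Hecke operator
at an odd prime $p$ reads
\begin{equation} \label{eq5}
a_n(\bfT_{p^2}g)=c(p^2n)+\frac{\kappa(p)}{p}\Big(\frac np\Big)c(n)
+\frac{\kappa(p)^2}{p}\,c(n/p^2).
\end{equation}
The form $g\theta$ has weight $k+1$ and character $\chi\chi_{-4}^{k+1}$.
So the coefficients of $g$ lie in a finite extension of $\bbQ_2$ and are
bounded. We say that $g$ is {\it defined over $E$} if $E$ contains its
coefficients and the values of $\chi$. In that case
$g=\theta\cdot(g\theta)/\theta^2$ lies in $W\otimes E$, and
$\langle u\rangle g=\kappa(u)g$.

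For a positive integer $t$ we define
\[
g_t=\sum_{n\in[t]}\kappa\big(\sqrt{n/t_0}\,\big)^{-1}c(n)\,q^n .
\]
The square root is taken in $\bbZ_2^\times$, and its sign does not matter.
The factor involving $\kappa$ removes the dependence on the weight and on
the character, as the next lemma shows.

\begin{lemma} \label{Linv}
If $g$ is defined over $E$, then $g_t$ lies in $W\otimes E$ and is fixed
by all $\langle u\rangle$.
\end{lemma}

\begin{proof}
The series $\partial\theta/\theta=\partial(\theta^2)/2\theta^2$ has
integer coefficients and lies in $V\otimes E$. Hence it lies in $V$. By
(c), $\langle u\rangle$ multiplies it by $u^2$. Therefore $\partial$
preserves $W$, and the relation
$\langle u\rangle\partial=u^2\partial\langle u\rangle$ holds on $W$.

For a continuous function $\phi:\bbZ_2\to\calO$, let $\phi(\partial)$ be
the operator which multiplies the $n$-th coefficient by $\phi(n)$. We
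claim that $\phi(\partial)$ preserves $W$ and that
$\langle u\rangle\phi(\partial)=\phi(u^2\partial)\langle u\rangle$. If
$\phi$ is a polynomial with coefficients in $E$, this holds because
$\calO[[q]]/W$ is torsion-free. By Mahler's theorem every $\phi$ is a
uniform limit of such polynomials, and the claim follows since $W$ is
complete.

Now take $\phi(n)=\kappa(\sqrt{n/t_0})^{-1}$ on $[t]$ and $\phi=0$
elsewhere. Then $g_t=\phi(\partial)g$ and
$\phi(u^2n)=\kappa(u)^{-1}\phi(n)$. This proves the lemma.
\end{proof}

\section{Fourier coefficients of eigenforms} \label{S4}

Consider the $E$-span of all the series $g_t$, where $g$ runs over the
forms defined over $E$ in all the spaces $M_{k+1/2}(2^r,\chi)$. Let $L_t$
be the intersection of this span with $\calO[[q]]$. For odd primes $p$ we
define commuting operators $\tau_p$ on power series by
\[
a_n(\tau_ph)=a_{p^2n}(h)+\frac1p\Big(\frac np\Big)a_n(h)
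+\frac1p\,a_{n/p^2}(h).
\]
Formula \eqref{eq5} gives
\begin{equation} \label{eq6}
(\bfT_{p^2}g)_t=\kappa(p)\,\tau_p\,g_t .
\end{equation}
Hence $\tau_p$ preserves $L_t$.

\begin{lemma} \label{Lred}
Reduction of coefficients is an isomorphism from $L_t/\varpi L_t$ onto
$\calF_t\otimes\bbF$. It carries $\tau_p$ to $T_p^2$.
\end{lemma}

\begin{proof}
By the definition of $L_t$, the map $L_t/\varpi L_t\to\bbF[[q]]$ is
injective. By Lemma \ref{Linv}, $L_t$ consists of invariant elements of
$W$. So the image lies in $\bbF[\Delta]$, and hence in
$\calF_t\otimes\bbF$. If $n\in[t]$ and $g$ is the classical form
$\theta\Delta^n$, then $g_t$ reduces to $\Delta^n$. Thus the image is all
of $\calF_t\otimes\bbF$. The last assertion is \eqref{eq3}.
\end{proof}

It follows that $\tau_3$ and $\tau_5$ are locally nilpotent on
$L_t/\varpi^iL_t$ for every $i$. So the ring $R=\calO[[X,Y]]$ acts on the
discrete module $L_t\otimes E/\calO$, with $X=\tau_3$ and $Y=\tau_5$. The
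Pontryagin dual of this module is $L_t^*=\Hom_{\calO}(L_t,\calO)$, which
is therefore a compact $R$-module.

\begin{prop} \label{Pfree}
The $R$-module $L_t^*$ is free of rank one, generated by $a_{t_0}$.
\end{prop}

\begin{proof}
The quotient $L_t^*/\varpi L_t^*$ is dual to the $\varpi$-torsion of
$L_t\otimes E/\calO$, that is, to $L_t/\varpi L_t$. By Lemma \ref{Lred}
and Proposition \ref{Pmod2}, the map $R\to L_t^*$ given by
$P\mapsto P\cdot a_{t_0}$ is bijective modulo $\varpi$. Both modules are
torsion-free and $\varpi$-adically complete, so the map is bijective.
\end{proof}

The rest of the paper, apart from Section \ref{S6}, rests on the following
consequence.

\begin{thm} \label{Tuniv}
There are power series $P_n\in\bbZ_2[[X,Y]]$ for $n\geq 1$, reducing to
$\bar P_n$ modulo $2$, with the following property. Let $k$, $r$ and
$\chi$ be arbitrary, and let $g=\sum c(n)q^n\in M_{k+1/2}(2^r,\chi)$ be an
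eigenform of $\bfT_9$ and $\bfT_{25}$ with eigenvalues $\lambda_3$ and
$\lambda_5$. Then $|\lambda_3|_2<1$, $|\lambda_5|_2<1$ and
\begin{equation} \label{eq7}
c(n)=\kappa\big(\sqrt{n/n_0}\,\big)\,
P_n\Big(\frac{\lambda_3}{\kappa(3)},\frac{\lambda_5}{\kappa(5)}\Big)\,
c(n_0).
\end{equation}
\end{thm}

\begin{proof}
By Proposition \ref{Pfree} there is a unique $P_n\in R$ such that
$a_n=P_n\cdot a_{n_0}$ on $L_n$. It reduces to $\bar P_n$. The module $L_n$
for $\bbQ_2$ is contained in the one for $E$. Restricting the identity to
it and using uniqueness, we see that $P_n$ does not depend on $E$ and has
coefficients in $\bbZ_2$.

Choose $E$ so that $g$ is defined over $E$. By \eqref{eq6} we have
$\tau_pg_t=\kappa(p)^{-1}\lambda_pg_t$ for $p=3,5$ and all $t$. Since $g$ is
not constant, some $g_t$ is non-zero, and a multiple of it lies in $L_t$
but not in $\varpi L_t$. Local nilpotence now gives $|\lambda_p|_2<1$.
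Evaluating $a_n=P_n\cdot a_{n_0}$ on $g_n$ gives \eqref{eq7}.
\end{proof}

\begin{cor} \label{Cbasic}
Let $g$ be as in Theorem \ref{Tuniv} and let $t$ be basic. Then
$|c(n)|_2\leq|c(t)|_2$ for all $n\in[t]$. In particular, if $c(n)\neq 0$
for some $n\in[t]$, then $c(t)\neq 0$.
\end{cor}

\begin{proof}
By \eqref{eq7} we have $|c(n)|_2\leq|c(t_0)|_2$. Equality holds for $n=t$,
because $P_t$ is a unit by Proposition \ref{Pmod2}(i).
\end{proof}

\section{Automorphic representations} \label{S5}

As in \cite{LS}, we let $x(u)$, $y(u)$, $h(s)$ and $w(s)$ be the standard
lifts to $G(\bbQ_v)$ of
\[
\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\u&1\end{pmatrix},\quad
\begin{pmatrix}s&0\\0&s^{-1}\end{pmatrix},\quad
\begin{pmatrix}0&s\\-s^{-1}&0\end{pmatrix}.
\]
The elements $h(s)$ commute with one another. Let $\psi=\prod\psi_v$ be
the character of $\bbA/\bbQ$ with $\psi_\infty(u)=e^{2\pi iu}$. For
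$t\in\bbQ^\times$ put $\psi^t(u)=\psi(tu)$, and let $\chi_t$ be the
character attached to $\bbQ(\sqrt t)$. A {\it $\psi^t$-Whittaker
functional} on a representation of $G(\bbQ_p)$ is a functional $\ell$ such
that $\ell(x(u)v)=\psi_p(tu)\ell(v)$ for all $u$ and $v$.

Let $\pi\in\calA_k$. Fix a lowest weight vector in $\pi_\infty$ and a
spherical vector in $\pi_p$ for each odd $p$. Every $v\in\pi_2$ then
determines an automorphic form, and hence a holomorphic cusp form
\[
g_v=\sum_{0<n\in\bbZ[1/2]}c_v(n)\,q^n
\]
of weight $k+\frac12$. We use the usual dictionary; see \cite{Ge} and
\cite{W2}. The map $v\mapsto g_v$ is injective, by strong approximation.
Up to a non-zero constant, $c_v(n)$ is the $\psi^n$-Fourier coefficient of
the automorphic form at the identity. Thus $v\mapsto c_v(n)$ is a
$\psi^n$-Whittaker functional on $\pi_2$, and $c_{h(2^e)v}(n)$ is a
non-zero multiple of $c_v(4^en)$. If $v$ is fixed by $x(\bbZ_2)$ and is an
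eigenvector for $h(\bbZ_2^\times)$, then $g_v$ lies in
$M_{k+1/2}(2^r,\chi)$ for some $r$ and $\chi$. It is then an eigenform of
$\bfT_{p^2}$ for all odd $p$.

\begin{thm} \label{Tglobal}
Let $\pi\in\calA_k$ and let $t$ be basic. The functional $v\mapsto c_v(t)$
is non-zero if and only if $\pi_2$ has a non-zero $\psi^t$-Whittaker
functional.
\end{thm}

\begin{proof}
One direction is clear. For the other, let $\ell$ be a non-zero
$\psi^t$-Whittaker functional. Let $\Phi$ be the Schwartz function on
$\bbQ_2$ such that $n\mapsto\int\Phi(u)\psi_2(nu)\,du$ is the
characteristic function of $[t]$. Define an operator $\Pi$ on $\pi_2$ by
\[
\Pi v=\int_{\bbQ_2}\Phi(u)\,x(u)v\,du .
\]
Then $\ell(\Pi v)=\ell(v)$, so $\Pi\neq 0$. Moreover $c_{\Pi v}(n)=0$ for
$n\notin[t]$.

Since $[t]$ is stable under multiplication by squares of units, $\Pi$
commutes with $h(\bbZ_2^\times)$. Hence the image of $\Pi$ contains an
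eigenvector $v\neq 0$ for $h(\bbZ_2^\times)$. The form $g_v$ is non-zero
and is supported on the positive integers in $[t]$. In particular $v$ is
fixed by $x(\bbZ_2)$. Corollary \ref{Cbasic} applies to $g_v$ and gives
$c_v(t)\neq 0$.
\end{proof}

To pass to $L$-values we need the following results of Waldspurger
\cite{W1}, \cite{W3}. Let $\pi'$ be the cuspidal representation of
$\PGL_2(\bbA)$ generated by a newform of weight $2k$, and let $t$ be a
positive rational number. Let $\pi_v$ be the local theta lift of $\pi'_v$
with respect to $\psi^t_v$.
\begin{enumerate}
\item[(W1)] The representation $\pi_v$ is irreducible, and it depends on
$t$ only through its square class in $\bbQ_v^\times$. The representation
$\pi_\infty$ is the holomorphic discrete series of lowest weight
$k+\frac12$. Each $\pi_p$ has a non-zero $\psi^t$-Whittaker functional.
\item[(W2)] If $\pi'_p$ is the principal series induced from $\mu$, then
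$\pi_p$ is the principal series induced from $\mu\chi_t$ times a genuine
character which depends only on $\psi_p$. It is unramified if $p$ is odd
and $\mu\chi_t$ is unramified.
\item[(W3)] If the root number of $\pi'$ is $+1$, then $\pi=\otimes\pi_v$
is a cuspidal automorphic representation. If moreover $\pi$ has a non-zero
$\psi^{tb}$-Fourier coefficient, then
$L(\frac12,\pi'\otimes\chi_b)\neq 0$.
\end{enumerate}
Below, $f\otimes\chi_D$ denotes the newform attached to the twist of $f$.

\begin{thm} \label{TL}
Let $f$ be a newform in $S_{2k}(2^r)$, where $k\geq 1$ and $r\geq 0$. Let
$D$ be a fundamental discriminant such that $|D|$ is basic. Then
$L(f\otimes\chi_D,k)\neq 0$ if and only if the root number of
$f\otimes\chi_D$ is $+1$.
\end{thm}

\begin{proof}
If the root number is $-1$, the value vanishes by the functional equation.
Suppose that it is $+1$. Let $\pi'$ be generated by $f\otimes\chi_D$ and
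take $t=|D|$. Then $\pi'\otimes\chi_t$ is unramified at all odd primes. By
(W1), (W2) and (W3), $\pi$ belongs to $\calA_k$ and $\pi_2$ has a non-zero
$\psi^t$-Whittaker functional. By Theorem \ref{Tglobal}, $\pi$ has a
non-zero $\psi^t$-Fourier coefficient. Now (W3) with $b=1$ gives
$L(\frac12,\pi')\neq 0$.
\end{proof}

\section{Forms of arbitrary level} \label{S6}

Theorem \ref{TL} does not hold in all levels, as elliptic curves of rank
two show. We shall see, however, that a fixed finite set of Shimura lifts
suffices in all weights.

\begin{thm} \label{TN}
For every odd $N$ there is a constant $B(N)$ with the following property.
Let $g=\sum c(n)q^n$ be a non-zero cusp form of weight $k+\frac12$ on
$\Gamma_0(2^rN)$ with character $\chi$, where $k$, $r$ and $\chi$ are
arbitrary. Then $c(tm^2)\neq 0$ for some positive integers $t\leq B(N)$
and $m$.
\end{thm}

\begin{proof}
We may assume that $N\geq 3$. Let $\bbT$ be the $2$-adic Hecke algebra of
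modular forms of all integral weights on $\Gamma_1(N^2)$, generated
topologically by the Hecke and diamond operators prime to $2N$. It is a
finite product of complete Noetherian local rings with finite residue
fields; see Section 2 of \cite{Em}. Let $\mathfrak a$ be the ideal
generated by $2$ and by the squares of the elements of the Jacobson radical.
Then $\bbT/\mathfrak a$ is finite. So there is a constant $B_0$ such that
every $T_n$ with $(n,2N)=1$ is congruent modulo $\mathfrak a$ to some
$T_{n'}$ with $(n',2N)=1$ and $n'\leq B_0$.

Choose an integer $d$, composed of primes dividing $2N$, such that
\[
g'=\sum_{(n,2N)=1}c(dn)\,q^n\neq 0.
\]
This is a cusp form on $\Gamma_0(2^{r+2}N^2)$ with some character $\chi'$;
see Section 1 of \cite{Sh}. The module generated by $g'$ under the
$\bfT_{p^2}$ with $p\nmid 2N$ contains a common eigenform $g''$. It is
supported on integers prime to $2N$. We choose $E$ large enough and scale
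$g''$ so that it has coefficients in $\calO$ and a non-zero reduction $h$.

The series $h$ is also the reduction of the form $g''\theta$ of integral
weight. By (b) and (d) in Section \ref{S3}, it is a function on
$X_1(N^2)_{\bbF}$ with poles only at the supersingular points. We multiply
it by a large power of the Hasse invariant, whose $q$-expansion is $1$. In
this way $h$ becomes the reduction of a form on $\Gamma_1(N^2)$, so that
$\bbT$ acts on it. It is an eigenvector of the diamond operators, and the
computation which gave \eqref{eq3} now gives
\[
a_n(T_p^2h)=a_{p^2n}(h)+\chi'(p)\Big(\frac np\Big)a_n(h)
+\chi'(p)^2a_{n/p^2}(h).
\]
This is the reduction of $a_n(\bfT_{p^2}g'')$. So $h$ is an eigenvector of
every $T_p^2$. Since squaring is a ring homomorphism modulo $2$, $h$ is an
eigenvector of $T^2$ for every $T\in\bbT$. The eigenvalue is zero if $T$
lies in the radical. Hence $\mathfrak a h=0$.

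Since $a_n(h)=a_1(T_nh)$ for $(n,2N)=1$, it follows that $a_n(g'')\neq 0$
for some $n\leq B_0$. This coefficient is a linear combination of
coefficients of $g$ with indices in $dn\,\bbQ^{\times2}$. The square-free
part of $dn$ is at most $2NB_0$, so we can take $B(N)=2NB_0$.
\end{proof}

\begin{cor} \label{CN}
For every odd $N$ there is a constant $B'(N)$ with the following property.
For all $k$ and $r$, and every newform $f\in S_{2k}(2^rN)$, there is a
fundamental discriminant $D$ with $|D|\leq B'(N)$ and
$L(f\otimes\chi_D,k)\neq 0$.
\end{cor}

\begin{proof}
Choose $a$ such that $f\otimes\chi_a$ has root number $+1$. Either $a=1$
will do, or a negative fundamental discriminant in whose field all primes
dividing $2N$ split. Let $\pi'$ be generated by $f\otimes\chi_a$, and let
$\pi$ be the cuspidal representation given by (W3) for $t=|a|$. It is
unramified at the primes not dividing $2N$.

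Let $p\mid N$. The conductor of $\pi'_p$ is bounded in terms of $N$. So
$\pi'_p$ is either one of finitely many square integrable representations,
or a principal series induced from a character of bounded conductor. By
(W1) and (W2), $\pi_p$ has a non-zero vector fixed by a congruence subgroup
of bounded level. We translate this vector by a power of $h(p)$ so that it
is fixed by $x(\bbZ_p)$, and then decompose it under $h(\bbZ_p^\times)$.
Doing the same at $2$, we find in $\pi$ a non-zero form with character on
some $\Gamma_0(2^{r'}N')$, where $N'$ is odd and depends only on $N$.

By Theorem \ref{TN}, $\pi$ has a non-zero $\psi^{t'}$-Fourier coefficient
with $t'\leq B(N')$. By (W3), the twist of $f$ by $\chi_{at'/t}=\chi_{\pm t'}$
has a non-zero central value.
\end{proof}

\section{Kohnen's plus space} \label{S7}

Throughout this section $D$ is a fundamental discriminant with
$(-1)^kD>0$. Here is our main result.

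\begin{thm} \label{Tplus}
Suppose that $|D|$ is basic.
\begin{enumerate}[(i)]
\item Every Hecke eigenform in $S^+_{k+1/2}(4)$ has $c(|D|)\neq 0$.
\item The map $\calS_D: S^+_{k+1/2}(4)\to S_{2k}(1)$ is an isomorphism of
Hecke modules. It restricts to a bijection from the eigenforms with
$c(|D|)=1$ to the normalized eigenforms.
\end{enumerate}
In particular, $\calS_1$ is an isomorphism for every even $k$, and
$\calS_{-3}$ and $\calS_{-4}$ are isomorphisms for every odd $k$.
\end{thm}

\begin{proof}
If $f\in S_{2k}(1)$ is an eigenform, the root number of $f\otimes\chi_D$ is
$(-1)^k\chi_D(-1)=1$. So (i) follows from Theorem \ref{TL} and
\eqref{eq2}. By Kohnen's theorem, a basis of eigenforms $g$ of the plus
space corresponds to the basis of normalized eigenforms $f$ of
$S_{2k}(1)$. Since $\calS_D\,g=c(|D|)f$, (ii) follows from (i).
\end{proof}

Thus each representation in Theorem 25 of \cite{LS} determines an actual
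modular form, normalized by $c(1)=1$ or $c(3)=1$ according to the parity
of $k$.

We turn to the whole space $S_{k+1/2}(4)$. We need some local facts from
Sections 3 to 6 of \cite{LS}. Let $K$ be the inverse image of
$\SL_2(\bbZ_2)$ in $G(\bbQ_2)$. Let $K_0$ be the subgroup of index $6$
consisting of the elements which are upper triangular modulo $4$. Forms in
$S_{k+1/2}(4)$ come from vectors on which $K_0$ acts by a certain character
$\gamma$. An irreducible representation with such a vector either contains
the pseudo-spherical type or is a Steinberg representation $St$. In $St$
the vector $v$ is unique up to a scalar. It generates a representation of
$K$ of dimension $4$, and it is an eigenvector of $w(2^{-1})$. Finally, $St$
is a submodule of a principal series $I$ such that $I/St$ is an even Weil
representation, and $h(5)$ acts trivially on the Jacquet module of $I$.

\begin{lemma} \label{LSt}
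Let $St$ and $v$ be as above.
\begin{enumerate}[(i)]
\item If $t$ has odd $2$-adic valuation, then $St$ has a non-zero
$\psi^t$-Whittaker functional.
\item The vectors $x(u)h(2^e)v$, with $u\in\bbQ_2$ and $e\in\bbZ$, span $St$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The twisted Jacquet functor is exact, and $I$ has a non-zero
$\psi^t$-Whittaker functional. So it is enough to show that $I/St$ has none.
Suppose that $I/St$ is the even Weil representation attached to $\psi_2^b$.
In its model on even Schwartz functions of a variable $\xi$, the element
$x(u)$ acts by $\psi_2(bu\xi^2)$. Hence it has a non-zero
$\psi^t$-Whittaker functional only if $t\in b\,\bbQ_2^{\times2}$.

Its Jacquet module is given by evaluation at $\xi=0$. For $b=1$ the element
$h(5)$ acts trivially on it, because $h(5)$ fixes the characteristic
function of $\bbZ_2$, which is the vector giving $\theta$. For general $b$
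it therefore acts by the Hilbert symbol $(b,5)_2$. So $(b,5)_2=1$, which
means that $b$ has even valuation. This proves (i).

(ii) The cosets in $K/K_0$ are represented by $1$, $y(2)$ and $x(u)w(1)$
with $u$ modulo $4$. The six corresponding translates of $v$ lie in a space
of dimension $4$, so they satisfy a non-trivial linear relation. Since $K$
permutes the cosets transitively, we may assume that $y(2)v$ occurs in the
relation. Then $y(2)v$ is a combination of $v$ and the $x(u)w(1)v$. Next,
$w(1)v$ is a multiple of $h(2)v$, because $v$ is an eigenvector of
$w(2^{-1})$. So $Kv$ lies in the span of the vectors in (ii). This span is
stable under the Borel subgroup, and the Iwasawa decomposition finishes the
proof.
\end{proof}

For square-free $t$, Shimura's lift of index $t$ is
\[
\rSh_t\,g=\sum_{n\geq 1}\Big(\sum_{d\mid n}\Big(\frac{(-1)^k4t}{d}\Big)
d^{k-1}c\big(tn^2/d^2\big)\Big)q^n .
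\]
It maps $S_{k+1/2}(4)$ to $S_{2k}(2)$ and commutes with the Hecke
operators \cite{Sh}, \cite{N1}. Niwa \cite{N2} showed by a comparison of
traces that these two spaces are isomorphic as modules for the Hecke
operators at odd primes.

\begin{thm} \label{Tfull}
Let $t$ be even, square-free and basic; for example, $t=2$. Then
$\rSh_t:S_{k+1/2}(4)\to S_{2k}(2)$ is an isomorphism for every $k$.
\end{thm}

\begin{proof}
The dimensions agree, so it suffices to prove surjectivity. Put
$D=(-1)^k4t$. This is a fundamental discriminant and $|D|$ is basic. The
operator $\bfU_4\,g=\sum c(4n)q^n$ preserves $S_{k+1/2}(4)$. If $g$ is in
the plus space then $c(tm^2)=0$ for odd $m$. Comparing with \eqref{eq1}, we
find
\[
(\rSh_t\,g)(z)=(\calS_D\,g)(2z),\qquad \rSh_t(\bfU_4\,g)=\calS_D\,g .
\]
By Theorem \ref{Tplus}, the image of $\rSh_t$ contains all oldforms.

Let $f$ be a newform of level $2$. By Niwa's theorem there are
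$\pi\in\calA_k$ and $v\in\pi_2$ such that $g_v$ is a non-zero form in
$S_{k+1/2}(4)$ with the same eigenvalues as $f$ at odd primes. If $\pi_2$
contained the pseudo-spherical type, then these eigenvalues would occur in
the plus space by Theorem 25 of \cite{LS}, and hence in level one. So
$\pi_2$ is a Steinberg representation.

By Lemma \ref{LSt}(i) and Theorem \ref{Tglobal}, $v'\mapsto c_{v'}(t)$ is a
non-zero Whittaker functional on $\pi_2$. By Lemma \ref{LSt}(ii), it is
non-zero on some $h(2^e)v$. Hence $c_v(4^et)\neq 0$, and $e\geq 0$ since
$4^et$ must be an integer. The coefficients $c_v(tm^2)$ can be recovered
from $\rSh_t\,g_v$ by M\"obius inversion, so $\rSh_t\,g_v\neq 0$. By
multiplicity one it is a multiple of $f$. This completes the proof.
\end{proof}

We finish with two results about discriminants which are not basic. Let
$D_0=(-1)^k|D|_0$. This is the fundamental discriminant of smallest
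absolute value which has the same sign and the same $2$-adic square class
as $D$. Since $|D_0|$ is basic, every eigenform in the plus space has
$c(|D_0|)\neq 0$. For $k\geq 2$ put
\[
\rho_k(D)=\frac{L(1-k,\chi_D)}{L(1-k,\chi_{D_0})}\in\bbQ .
\]

\begin{thm} \label{Tcong}
Let $g=\sum c(n)q^n$ be a Hecke eigenform in $S^+_{k+1/2}(4)$. Then
$c(|D|)/c(|D_0|)$ and $\rho_k(D)$ are $2$-adically integral, and
\[
\frac{c(|D|)}{c(|D_0|)}\equiv\rho_k(D)\pmod 8 .
\]
Suppose that $D>0$ and $8\nmid\rho_2(D)$, or that $D<0$ and
$8\nmid\rho_3(D)$. Then $\calS_D$ is an isomorphism for all $k$ with
$(-1)^kD>0$.
\end{thm}

\begin{proof}
Cohen's Eisenstein series of weight $k+\frac12$ on $\Gamma_0(4)$ \cite{Co}
has $|D|$-th coefficient $L(1-k,\chi_D)\neq 0$ and eigenvalues
$\lambda_p=1+p^{2k-1}\equiv 1+p\pmod 8$. By a theorem of Hatada \cite{Ha},
the eigenvalues on $S_{2k}(1)$ also satisfy $\lambda_p\equiv 1+p\pmod 8$
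for odd $p$. In both cases $\kappa(3)=(-3)^k$ and $\kappa(5)=5^k$, so that
\[
\Big(\frac{\lambda_3}{\kappa(3)},\frac{\lambda_5}{\kappa(5)}\Big)
\equiv(4,6)\pmod 8 .
\]
By Theorem \ref{Tuniv}, both quotients are integral and congruent modulo
$8$ to $\kappa(\sqrt{D/D_0})\,P_{|D|}(4,6)$. The first factor is a unit and
the second does not depend on $k$. Under the last hypothesis the second
factor is not divisible by $8$. Then $c(|D|)\neq 0$ for every eigenform in
every weight, and the theorem follows.
\end{proof}

For example, $\rho_2(21)=10$ and $\rho_3(-31)=42$. So $\calS_{21}$ and
$\calS_{-31}$ are isomorphisms in all weights of the appropriate parity.

\begin{thm} \label{Tker}
There is an absolute constant $C'$ such that, for all $k$ and $D$,
\[
\dim\ker\calS_D\leq C'\sqrt k\,\sum_{p\mid D}\sqrt p .
\]
Equivalently, this bounds the number of normalized eigenforms
$f\in S_{2k}(1)$ with $L(f\otimes\chi_D,k)=0$.
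\end{thm}

\begin{proof}
Let $S$ be the lattice of forms in $S_{2k}(1)$ with coefficients in
$\bbZ_2$. Its reduction $S/2S$ is spanned by $\Delta,\dots,\Delta^d$, where
$d=\dim S_{2k}(1)\leq k$. The Hecke operators $T_3$ and $T_5$ are
topologically nilpotent on $S$, so
\[
P=P_{|D|}\big((-3)^{-k}T_3,\,5^{-k}T_5\big)
\]
is an endomorphism of $S$. It is diagonal in the basis of eigenforms. Since
$c(|D_0|)$ never vanishes, \eqref{eq7} shows that $\dim\ker\calS_D$ is the
rank of $\ker P$. This rank is at most the dimension of the kernel of
$\bar P=\bar P_{|D|}(T_3,T_5)$ on $S/2S$.

Group the powers $\Delta^i$ according to the $2$-adic valuation $e$ of $i$.
This decomposes $S/2S$ into Hecke submodules. The $e$-th one is isomorphic
to the span in $\calF$ of the $\Delta^i$ with $i$ odd and $i\leq d/2^e$. By
Theorem \ref{TNS}(iii) it is killed by $\frakm^j$ for some
$j\leq C\sqrt{k/2^e}$. By Theorem \ref{TNS}(i), the kernel of $\bar P$ on it
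has dimension at most
\[
\dim A/(\bar P,\frakm^j)\leq j\cdot\ord\bar P .
\]
We sum over $e$ and apply Proposition \ref{Pmod2}(ii) to obtain the bound.
The last assertion follows from \eqref{eq2}.
\end{proof}

\begin{thebibliography}{NS2}

\bibitem[BF]{BF} O. Balkanova and D. Frolenkov, {\em Moments of
$L$-functions and the Liouville--Green method.} J. Eur. Math. Soc.
{\bf 23} (2021), 1333--1380.

\bibitem[Co]{Co} H. Cohen, {\em Sums involving the values at negative
integers of $L$-functions of quadratic characters.} Math. Ann. {\bf 217}
(1975), 271--285.

\bibitem[CF]{CF} J. B. Conrey and D. W. Farmer, {\em Hecke operators and
the nonvanishing of $L$-functions.} Topics in number theory, 143--150,
Kluwer (1999).

\bibitem[Em]{Em} M. Emerton, {\em $p$-adic families of modular forms (after
Hida, Coleman, and Mazur).} S\'eminaire Bourbaki, Exp. 1013, Ast\'erisque
{\bf 339} (2011).

\bibitem[Ge]{Ge} S. Gelbart, {\em Weil's representation and the spectrum of
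the metaplectic group.} Lecture Notes in Math. {\bf 530}, Springer (1976).

\bibitem[Ha]{Ha} K. Hatada, {\em Eigenvalues of Hecke operators on
$\SL(2,\bbZ)$.} Math. Ann. {\bf 239} (1979), 75--96.

\bibitem[HI]{HI} K. Hiraga and T. Ikeda, {\em On the Kohnen plus space for
Hilbert modular forms of half-integral weight I.} Compos. Math. {\bf 149}
(2013), 1963--2010.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, {\em The non-vanishing of central
values of automorphic $L$-functions and Landau--Siegel zeros.} Israel J.
Math. {\bf 120} (2000), 155--177.

\bibitem[KT]{KT} E. Karasiewicz and S. Takeda, {\em Minimal depth $K$-types
for wild double covers and Shimura correspondences.} arXiv:2510.23265.

\bibitem[K1]{K1} N. Katz, {\em $p$-adic $L$-functions via moduli of elliptic
curves.} Proc. Sympos. Pure Math. {\bf 29} (1975), 479--506.

\bibitem[K2]{K2} N. Katz, {\em $p$-adic interpolation of real analytic
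Eisenstein series.} Ann. of Math. {\bf 104} (1976), 459--571.

\bibitem[Ko]{Ko} W. Kohnen, {\em Modular forms of half-integral weight on$\Gamma_0(4)$.} Math. Ann. {\bf 248} (1980), 249--266.

\bibitem[KZ]{KZ} W. Kohnen and D. Zagier, {\em Values of $L$-series of
modular forms at the center of the critical strip.} Invent. Math. {\bf 64}
(1981), 175--198.

\bibitem[LS]{LS} H. Y. Loke and G. Savin, {\em A representation theoretic
approach to Kohnen's plus space of modular forms of half integral weight.}
arXiv preprint (2009).

\bibitem[Lu]{Lu} W. Luo, {\em Nonvanishing of the central $L$-values with
large weight.} Adv. Math. {\bf 285} (2015), 220--234.

\bibitem[NS1]{NS1} J.-L. Nicolas and J.-P. Serre, {\em Formes modulaires
modulo $2$: l'ordre de nilpotence des op\'erateurs de Hecke.} C. R. Math.
Acad. Sci. Paris {\bf 350} (2012), 343--348.

\bibitem[NS2]{NS2} J.-L. Nicolas and J.-P. Serre, {\em Formes modulaires
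modulo $2$: structure de l'alg\`ebre de Hecke.} C. R. Math. Acad. Sci.
Paris {\bf 350} (2012), 449--454.

\bibitem[N1]{N1} S. Niwa, {\em Modular forms of half integral weight and the
integral of certain theta-functions.} Nagoya Math. J. {\bf 56} (1975),
147--161.

\bibitem[N2]{N2} S. Niwa, {\em On Shimura's trace formula.} Nagoya Math. J.
{\bf 66} (1977), 183--202.

\bibitem[OS]{OS} K. Ono and C. Skinner, {\em Non-vanishing of quadratic
twists of modular $L$-functions.} Invent. Math. {\bf 134} (1998), 651--660.

\bibitem[Sh]{Sh} G. Shimura, {\em On modular forms of half integral weight.}
Ann. of Math. {\bf 97} (1973), 440--481.

\bibitem[TW]{TW} S. Takeda and A. Wood, {\em Hecke algebra correspondences
for the metaplectic group.} Trans. Amer. Math. Soc. {\bf 370} (2018),
1101--1121.

\bibitem[W1]{W1} J.-L. Waldspurger, {\em Correspondance de Shimura.} J.
Math. Pures Appl. {\bf 59} (1980), 1--132.

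\bibitem[W2]{W2} J.-L. Waldspurger, {\em Sur les coefficients de Fourier des
formes modulaires de poids demi-entier.} J. Math. Pures Appl. {\bf 60}
(1981), 375--484.

\bibitem[W3]{W3} J.-L. Waldspurger, {\em Correspondances de Shimura et
quaternions.} Forum Math. {\bf 3} (1991), 219--307.

\end{thebibliography}
\end{document}
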